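\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\GL{\mathrm{GL}}
\def\Mat{\mathrm{M}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\TT{\mathbb T}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\bM{\textbf{M}}
\def\bQ{\textbf{Q}}
\def\bF{\textbf{F}}
\def\eps{\varepsilon}

\begin{document}

\title[Hypertranscendence modulo a prime]{Hypertranscendence and linear difference equations modulo a prime}
\author{Claude}
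\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a power series with integer coefficients satisfies no algebraic differential equation as soon as its reduction modulo one prime $p$ is an irrational Mahler function in a base prime to $p$. The series itself need not satisfy any functional equation or growth condition. This follows from a theorem in characteristic $p$: irrational solutions of linear Mahler equations, of linear $q$-difference equations, and of the Frobenius equations attached to $t$-motives have Hasse derivatives generating a field of infinite transcendence degree. There is no restriction on the order of the equation or on its Galois group. We also deduce that every period of a $t$-motive is either algebraic or hypertranscendental in this sense.
\end{abstract}
\maketitle

\section{Introduction}

A complex power series is \emph{hypertranscendental} if it satisfies no algebraic differential equation. Ever since H\"older's work on the gamma function \cite{Ho}, the usual way of proving this property has been to play a difference equation against a hypothetical differential equation. For linear equations, this line of research was completed by Adamczewski, Dreyfus, and Hardouin \cite{ADH}. They showed that a Laurent series satisfying a linear shift, $q$-difference, or Mahler equation over $\C(x)$ is rational or hypertranscendental.

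Such proofs need an exact identity. The Thue--Morse series
$$
\mathfrak t(x)=\prod_{n\geq0}(1-x^{2^n})=1-x-x^2+x^3-\cdots
$$
is hypertranscendental because $\mathfrak t(x)=(1-x)\mathfrak t(x^2)$. If we add arbitrary multiples of $3$ to its coefficients, this identity survives only modulo $3$. We will see that the new series is nevertheless hypertranscendental. Our guiding principle is the following.

\medskip
\noindent (P) \emph{To force hypertranscendence, it should be enough that the difference equation holds modulo a single prime.}
\medskip

\noindent The prime cannot be completely arbitrary. The generating series $c(x)$ of the Catalan numbers is algebraic, although its reduction modulo $2$ is an irrational solution of $c(x)=1+xc(x^2)$. Recall that a series is \emph{$b$-Mahler} if it satisfies a nontrivial linear equation, with polynomial coefficients, for the operator $x\mapsto x^b$, where $b\geq 2$.

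\begin{theo}\label{thm:cong}
Let $R$ be a subring of $\C$, let $\mathfrak p$ be a prime ideal of $R$ containing a prime number $p$, and let $f\in R[[x]]$. Assume that the reduction of $f$ modulo $\mathfrak p$ is not a rational function and that one of the following holds.
\begin{itemize}
\item[(i)] It is $b$-Mahler for some $b$ prime to $p$.
\item[(ii)] It satisfies a nontrivial linear $q$-difference equation, where $q\in\mathrm{Frac}(R/\mathfrak p)^*$ is not a root of unity.
\end{itemize}
Then $f$ is hypertranscendental over $\C(x)$.
\end{theo}

\begin{coro}\label{cor:auto}
Let $(a_n)$ be a sequence of integers and let $b,m\geq2$ be coprime. If $(a_n \bmod m)$ is $b$-automatic and not eventually periodic, then $\sum a_nx^n$ is hypertranscendental.
\end{coro}

Theorem \ref{thm:cong} contains the Mahler case of the theorem of \cite{ADH} (see Remark \ref{rem:ADH}). It also applies to nonlinear equations of any order and degree that become linear modulo a prime. For instance, for every polynomial $P$ with integer coefficients, the solution in $1+x\Z[[x]]$ of
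$$
f(x)=(1-x)f(x^2)+3x\,P\bigl(x,f(x),f(x^2),\dots,f(x^{2^n})\bigr)
$$
is hypertranscendental.

\subsection{Statement of the main result}\label{sec:main}

Theorem \ref{thm:cong} comes from a statement in positive characteristic. The \emph{Hasse derivatives} of a Laurent series $f$ are defined by $f(x+s)=\sum_{n\geq0}\partial^{(n)}(f)s^n$. Given a base field $k$, we say that $f$ is \emph{hyperalgebraic} if the $\partial^{(n)}(f)$, $n\geq0$, generate a field of finite transcendence degree over $k$. Otherwise, $f$ is \emph{hypertranscendental}. In characteristic zero, this is the usual notion. In characteristic $p$, some authors reserve the word for series whose Hasse derivatives are all algebraically independent. No general dichotomy can hold with that meaning, since $\partial^{(1)}(f^p)=0$. Our definition is insensitive to algebraic changes of variable (Section \ref{sec:taylor}), so it applies to Puiseux series.

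From now on, $k$ is an algebraically closed field of characteristic $p>0$. We consider two fields $K\subset F$, an automorphism $\rho$ of both, and a $K$-subalgebra $F_0$ of $F$, in three situations.

\medskip
\noindent\textbf{Case M.} Here $K=\bigcup_{j\geq1}k(x^{1/j})$, $F=\bigcup_{j\geq1}k((x^{1/j}))$, and $\rho(f)=f(x^b)$, where $b\geq2$ is prime to $p$. The algebra $F_0$ consists of all elements of $F$ satisfying a nontrivial linear $\rho$-equation over $K$.

\medskip
\noindent\textbf{Case Q.} The definitions of $K$, $F$, and $F_0$ are the same, but $\rho(f)=f(qx)$, where $q\in k^*$ is not a root of unity. A compatible system of roots of $q$ is fixed.

\medskip
\noindent\textbf{Case F.} The shift has finite order in characteristic $p$, and its place is taken by the Frobenius twist. Let $q$ be a power of $p$, let $\C_\infty$ be the completed algebraic closure of $\F_q((1/\theta))$, and let $k$ be the algebraic closure of $\F_q(\theta)$ in $\C_\infty$. Let $\TT\subset\C_\infty[[x]]$ be the ring of series converging on the closed unit disc. We take
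$$
K=k(x),\qquad F=\mathrm{Frac}(\TT),\qquad \rho\Bigl(\sum c_nx^n\Bigr)=\sum c_n^{1/q}x^n .
$$
The $K$-algebra $F_0$ is generated by the entries of all matrices $\Psi\in\GL_n(\TT)$, $n\geq1$, such that $\rho(\Psi)\Psi^{-1}\in\GL_n(K)$. These include the rigid analytic trivializations of all Anderson $t$-motives \cite{Pa}, for which the variable $x$ is usually called $t$.

\begin{theo}\label{thm:main}
In each of Cases \bM, \bQ, and \bF, every $f\in F_0$ either belongs to $K$ or is hypertranscendental.
\end{theo}

\begin{rem}
The condition $p\nmid b$ is necessary. If $p\mid b$ and $Y(x)=A(x)Y(x^b)$, then iterating the equation shows that all Hasse derivatives of $Y$ have their coordinates in the $K$-span of those of $Y$. Note also that algebraic series are hyperalgebraic. By Christol's theorem, Case \bM\ therefore includes Cobham's theorem for the two bases $p$ and $b$ (see \cite{AlSh} for both results).
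\end{rem}

The earlier work closest to these statements falls into three groups.
\begin{itemize}
\item In characteristic zero, the model for Theorem \ref{thm:main} is \cite{ADH}. Its proof uses the parametrized Galois theory of Hardouin and Singer \cite{HS}, a classification theorem of Cassidy \cite{Ca}, and results of Arreche and Singer \cite{ArSi} and of Sch\"afke and Singer \cite{SS}. All of these are confined to characteristic zero. We do not recover the shift case of \cite{ADH}, nor its $q$-difference case for algebraic $q$.
\item Reduction modulo primes was applied to Mahler functions by Adamczewski and Bell \cite{AB}. Garrabrant and Pak \cite{GP} used the parity of coefficients to rule out \emph{linear} differential equations.
\item In Case \bF, Maurischat \cite{Ma18} introduced prolongations of $t$-motives and proved that the Anderson--Thakur function is hypertranscendental. Further work in this direction is discussed in Section \ref{sec:appl}.
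\end{itemize}

\subsection{Strategy of proof}

The Hasse derivatives of order less than $N$ of a solution satisfy a larger linear system, with Galois group $G_N$. If the solution is hyperalgebraic, then $\dim G_N$ is bounded. Following \cite{ADH}, we iterate the operator to make the groups connected, and we treat irreducible systems and affine equations of order one separately.

For an irreducible system, we view the identity components of the $G_N$ as the truncations of a subgroup of $\GL_n(C[[s]])$, where $C$ is the field of constants. We prove a rigidity statement: when their dimensions are bounded, the resulting deformation of the representation is trivial. It replaces Cassidy's theorem, and it holds for every $p$ and over imperfect fields. Rigidity yields a difference module graded by $\Z/N\Z$ for every power $N$ of $p$. We then show that such a module has constant coefficients, which forces the original system to have rank one.

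For an affine equation of order one, algebraic dependence between derivatives produces a relation given by an additive polynomial. We exclude it by comparing orders of poles, and then Taylor coefficients.

\subsection{An application to number theory}\label{sec:appl}

Keep the notation of Case \bF. Consider the matrices $\Psi\in\GL_n(\TT)$ such that
\begin{equation}\label{eq:motive}
\rho(\Psi)=\Phi\Psi,\qquad \Phi\in\Mat_n(k[x]),\qquad \det\Phi=c\,(x-\theta)^e
\end{equation}
for some $c\in k^*$ and $e\geq0$. Such a matrix is entire, its coefficients lie in a finite extension of $\F_q((1/\theta))$ \cite[Proposition 3.1.3]{ABP}, and $\Psi(\theta)$ is invertible. The \emph{ring of periods} $\cP$ is the $k$-algebra generated by the entries of all the matrices $\Psi(\theta)^{\pm1}$. It contains the Carlitz period, the Carlitz zeta and multizeta values \cite{AT}, and the periods, quasi-periods, and logarithms of algebraic points of all Drinfeld modules over $k$ \cite{CP}.

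A period is a Laurent series in some uniformizer $u\in k$, so one can ask whether it is hyperalgebraic over $k$. The answer does not depend on $u$. For a period separable over $\F_q((1/\theta))$, one may equally use the Hasse derivatives with respect to $\theta$.

\begin{theo}\label{thm:periods}
Every element of $\cP$ is either algebraic over $\F_q(\theta)$ or hypertranscendental.
\end{theo}

In particular, a transcendental period remains transcendental over the field generated by $k$ and the reductions modulo $p$ of all differentially algebraic series in $\Z[[1/\theta]]$. That field contains the reductions of all modular forms with integer coefficients.

Derivatives of periods were first studied by Denis and Brownawell \cite{De,BD}. Maurischat \cite{Ma22} proved that the Carlitz period and all its Hasse derivatives are algebraically independent, and Namoijam \cite{Na} treated periods and logarithms of Drinfeld modules. Series attached to multizeta and gamma values are studied in \cite{Mat,HM}, and prolongations of Anderson modules in the recent work of Maurischat and Namoijam \cite{MN}. These papers prove algebraic independence, which is more precise than our conclusion in the cases they cover. Theorem \ref{thm:periods}, on the other hand, applies to every single period, with no information about its motive.

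\subsection{Organization of the paper}
Section \ref{sec:galois} recalls difference Galois theory, and Section \ref{sec:param} brings Hasse derivatives into it. Section \ref{sec:aux} contains the auxiliary results. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and its applications in Section \ref{sec:conseq}.

\section{Difference Galois theory}\label{sec:galois}

\subsection{Systems and Picard--Vessiot rings}

The fields $K$ and $F$ have the same field $C$ of $\rho$-constants. It is $k$ in Cases \bM\ and \bQ, and $\F_q(x)$ in Case \bF. The extensions $F/K$ and $K/C$ are separable.

A \emph{difference module} is a finite-dimensional $K$-vector space with a bijective $\rho$-semilinear operator. To a system
\begin{equation}\label{eq:sys}
\rho(Y)=AY,\qquad A\in\GL_n(K),
\end{equation}
we attach the module $M_A=K^n$ with the operator $\Sigma_A(Y)=A^{-1}\rho(Y)$. The change of basis $Y=HY'$ replaces $A$ by the \emph{equivalent} matrix $\rho(H)^{-1}AH$. The $j$-th iterate of \eqref{eq:sys} is $\rho^j(Y)=A_{[j]}Y$, where $A_{[j]}=\rho^{j-1}(A)\cdots\rho(A)A$.

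In Cases \bM\ and \bQ, every system has a Picard--Vessiot ring, unique up to isomorphism. This is a simple difference ring $R=K[U,\det U^{-1}]$ with $\rho(U)=AU$. In Case \bF, we only consider systems having a fundamental matrix $U\in\GL_n(F_0)$, and we set $R=K[U,\det U^{-1}]$. We use the following facts. See \cite[Chapter 1]{vdPS} and \cite{Ma17} for the general theory, and \cite[Section 4]{Pa} for Case \bF.

\begin{theo}\label{thm:PV}
One has $R^\rho=C$. The ring $\cO(G)=(R\otimes_KR)^\rho$ is the coordinate ring of a smooth linear algebraic group $G$ over $C$, the Galois group of the system. Moreover, the following properties hold.
\begin{itemize}
\item[(a)] $\operatorname{Spec}R$ is a $G$-torsor over $K$, that is, $R\otimes_KR=R\otimes_C\cO(G)$.
\item[(b)] The functor $\omega(E)=(E\otimes_KR)^\rho$ is a tensor equivalence from the category generated by $M_A$ (under sums, tensor products, duals, and subquotients) to the category of finite-dimensional representations of $G$. It satisfies $E\otimes_KR=\omega(E)\otimes_CR$.
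\item[(c)] In Case \bF, $G$ is connected and $R$ is geometrically integral over $K$.
\end{itemize}
\end{theo}

In Cases \bM\ and \bQ, smoothness holds because a simple difference ring is reduced and $K$ is perfect.

A point of $k$ is a \emph{singularity} of $A\in\GL_n(k(x))$ if it is a pole of $A$ or of $A^{-1}$.

\begin{lem}\label{lem:Fq}
In Case \bF, every finite-dimensional $\rho$-stable $K$-subspace $E$ of $F_0$ has a basis in which the matrix of $\rho$ has no singularity in $\overline{\F}_q$.
\end{lem}

\begin{proof}
The elements of $K$ without poles in $\overline{\F}_q$ form a principal ideal domain $O$, with $\rho(O)=O$. Using block diagonal matrices, we may assume that $E$ lies in the $K$-span of the monomials of degree at most $D$ in the entries of a single $\Psi\in\GL_n(\TT)$. The matrix $\rho(\Psi)\Psi^{-1}$ and its inverse have entries in $K\cap\TT\subset O$. So the $O$-span $L$ of these monomials satisfies $\rho(L)=L$. Any $O$-basis of $E\cap L$ has the required property.
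\end{proof}

\subsection{Iterating the operator}

In Case \bF\ we never iterate, and the words ``$j$ sufficiently divisible'' mean $j=1$. We write $G^0$ for the identity component of $G$.

\begin{lem}\label{lem:iterate}
Let $R^0$ be the ring of a connected component of $\operatorname{Spec}R$. For $j$ sufficiently divisible, $R^0$ is a Picard--Vessiot ring for the $j$-th iterate of \eqref{eq:sys}, with Galois group $G^0$.
\end{lem}

\begin{proof}
We may assume that we are in Case \bM\ or \bQ. We first check that no positive power of $\rho$ extends to a proper finite field extension $K(y)$ of $K$. It is enough to treat $\rho$ itself. Taking a root of $x$ as the new variable, we may assume that the minimal polynomial of $y$ has coefficients in $k(x)$ and that $\rho(y)\in k(x,y)$. Let $X$ be the smooth projective curve with function field $k(x,y)$, let $g$ be its genus, and let $Z$ be the set of zeros and poles of $x$ on $X$. Then $\rho$ defines an endomorphism $\psi$ of $X$ with $\psi^{-1}(Z)=Z$.

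In Case \bM, $\psi$ is separable of degree $b$ and totally ramified along $Z$. The Riemann--Hurwitz formula gives $(b-1)(2g-2+\#Z)\leq0$. In Case \bQ, $\psi$ is an automorphism of infinite order of $X\setminus Z$, so again $2g-2+\#Z\leq0$. Hence $g=0$ and $\#Z=2$. Thus $k(x,y)$ is generated by a root of $x$, and $y\in K$.

The ring $R^{G^0}$ is a finite \'etale $K$-algebra stable under $\rho$. By the above, it is a product of copies of $K$, say $j_0$ of them. So $R$ is a product of $j_0$ rings, permuted transitively by $\rho$. Each of them is the ring of a $G^0$-torsor over $K$, and is therefore a domain. The factor $R^0$ is $\rho^{j_0}$-simple. If $j_0\mid j$ and $I$ is a nonzero $\rho^j$-ideal of $R^0$, the product of the $\rho^{ij_0}(I)$, $0\leq i<j/j_0$, is a nonzero $\rho^{j_0}$-ideal, so $I=R^0$. Thus $R^0$ is a Picard--Vessiot ring for $\rho^j$. Its Galois group contains $G^0$ and has the same torsor, so it equals $G^0$.
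\end{proof}

\section{The parametrized framework}\label{sec:param}

\subsection{Taylor expansions}\label{sec:taylor}

Let $\mathcal B$ be a domain containing a field $L$. A series in $\mathcal B[[s]]$ is \emph{small} over $L$ if its coefficients generate an $L$-algebra of finite transcendence degree. Small series form an $L[[s]]$-algebra.

\begin{lem}\label{lem:small}
Let $\eps\in sL[[s]]$ be nonzero. A series $\sum c_ns^n$ is small if and only if $\sum c_n\eps^n$ is small.
\end{lem}

\begin{proof}
Write $\eps=\lambda s^e+\cdots$ with $\lambda\neq0$. The coefficient of $s^{ne}$ in the second series is $\lambda^nc_n$ plus a linear combination of $c_0,\dots,c_{n-1}$. So the coefficients of the two series have the same $L$-span.
\end{proof}

If $x=g(u)$ is an algebraic change of uniformizer, then $\eps=g(u+s)-g(u)$ has coefficients algebraic over $k(u)$. By the lemma, $x$ and $u$ define the same notion of hyperalgebraicity. Hyperalgebraic elements form a field. It is relatively algebraically closed, by Hensel's lemma for separable extensions, and because a series is small if its $p$-th power is.

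In Cases \bM\ and \bQ, we take a root of $x$ as the new variable whenever convenient. Thus, finitely many given elements of $K$ and $F$ may be assumed to lie in
$$
K_1=k(x)\qquad\text{and}\qquad F_1=k((x)).
$$
In Case \bF, we set $K_1=K$ and $F_1=F$. For $f\in F_1$, put
$$
T(f)=f((1+s)x)=\sum_{n\geq0}\delta_n(f)s^n,\qquad \delta_n=x^n\partial^{(n)} .
$$
We let $\rho$ act on $s$ by $\rho(1+s)=(1+s)^b$, with the convention that $b=1$ in Cases \bQ\ and \bF. Then $T$ is a ring homomorphism and
$$
T\rho=\rho T .
$$
In particular, $\rho$ preserves hyperalgebraicity.

\emph{The letter $N$ always denotes a power of $p$.} For $r\in\Z/N\Z$, the \emph{section} $f_r$ of $f=\sum c_nx^n$ is the sum of the terms with $n\equiv r \pmod N$. We have
$$
T(f)\equiv\sum_{r\in\Z/N\Z}(1+s)^rf_r\pmod{s^N}.
$$
Hence the sections of $f$ and the $\delta_n(f)$, $n<N$, have the same $\F_p$-span.

\subsection{Prolongations}

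Let $A\in\GL_n(K_1)$. The $N$-th \emph{prolongation} of \eqref{eq:sys} is the system $\rho(Y)=T(A)Y$ modulo $s^N$, viewed as a system of size $nN$ over $K$ (compare \cite{HS,Ma18}). Its module is $P_N=(K[s]/s^N)^n$, with the operator $T(A)^{-1}\rho$. In Case \bF, the block matrix attached to $T(\Psi)$ modulo $s^N$ is invertible over $\TT$ whenever $\Psi$ is. So $F_0$ is stable under the $\delta_n$, and prolongations have fundamental matrices over $F_0$.

Let $R_N$ and $G_N$ be the Picard--Vessiot ring and the Galois group of $P_N$. Since $P_N$ is a quotient of $P_{pN}$, we may choose the rings $R_N$ nested and their components $R_N^0$ compatible. The maps $G_{pN}^0\to G_N^0$ are surjective.

By Lemma \ref{lem:iterate}, $V_N=\omega(P_N)$ is the space of solutions of the $j$-th iterate of the prolongation in $(R_N^0[s]/s^N)^n$, for $j$ sufficiently divisible. For such $j$, the operator $\rho^j$ fixes $s$ modulo $s^N$. Hence $V_N$ is a free $C[s]/s^N$-module of rank $n$, on which $G_N^0$ acts linearly and faithfully, and $V_N=V_{pN}/s^NV_{pN}$.

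\begin{propo}\label{prop:bounded}
Assume that \eqref{eq:sys} has a solution $\mathbf f\in F_1^n$ whose coordinates are hyperalgebraic and linearly independent over $K$. Then $\dim G_N$ is bounded independently of $N$.
\end{propo}

\begin{proof}
Let $\cA_N\subset F$ be the $K$-algebra generated by the coefficients of $T(\mathbf f)$ modulo $s^N$. Its transcendence degree is at most some $m$ independent of $N$. Since $T(\mathbf f)$ solves the prolongation, $\cA_N$ is a quotient of the symmetric algebra of the dual of $P_N$, compatibly with $\rho$. Applying $\omega$, we obtain a closed $G_N$-stable subscheme $X_N$ of $V_N$ with
$$
\cO(X_N)\otimes_CR_N=\cA_N\otimes_KR_N .
$$
Thus $\dim X_N\leq m$. The scheme $X_N$ is geometrically reduced, since $F/K$ and $K/C$ are separable and $R_N$ is smooth over $K$.

The projection $X_N\to X_1$ is dominant, because $\cA_1\subset\cA_N$. By linear independence, $X_1$ lies in no linear hyperplane. So there are $n$ points of $X_N(\overline C)$ whose images form a basis of $V_1\otimes\overline C$. They form a basis of $V_N\otimes\overline C$ over $\overline C[s]/s^N$. An element of $G_N^0(\overline C)$ is determined by its action on them, and therefore $\dim G_N\leq nm$.
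\end{proof}

\begin{defi}
A matrix $A\in\GL_n(K_1)$ is \emph{integrable} if, for every $N$, there are $j\geq1$ and $B\in\GL_n(K_1[s]/s^N)$ such that
\begin{equation}\label{eq:int}
B\equiv I\pmod s\qquad\text{and}\qquad \rho^j(B)A_{[j]}=T(A_{[j]})B .
\end{equation}
\end{defi}

If \eqref{eq:int} holds for $j$, it holds for all multiples of $j$. A change of basis $H\in\GL_n(K_1)$ replaces $B$ by $T(H)^{-1}BH$.

\section{Auxiliary results}\label{sec:aux}

\subsection{Rigidity of irreducible groups}

The next statement is in the spirit of the theorems of Cassidy \cite{Ca} and Pink \cite{Pi}, but its proof uses neither.

\begin{propo}\label{prop:rigid}
Let $C$ be any field of characteristic $p$. For each $N$, let $H_N$ be a smooth connected $C$-subgroup of the group of $C[s]$-linear automorphisms of $V_N=(C[s]/s^N)^n$. Assume that reduction maps $H_{pN}$ onto $H_N$, that $\dim H_N\leq m$ for all $N$, and that $V_1$ is an irreducible representation of $H_1$. Then $V_N$ is a semisimple representation of $H_N$ for every $N$.
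\end{propo}

\begin{proof}
Let $\cA_N\subset\Mat_n(C[s]/s^N)$ be the linear span of $H_N$. This is a $C$-algebra, $\overline\cA_N=\cA_N\otimes\overline C$ is spanned by $H_N(\overline C)$, and the subrepresentations of $V_N$ are its $\cA_N$-submodules. The maps $\cA_{pN}\to\cA_N$ are surjective. Let $J_N$ be the kernel of $\cA_N\to\cA_1$, which is a nilpotent ideal. We first bound its nilpotency index independently of $N$, working over $\overline C$.

Let $U_N$ be the unipotent radical of $H_N$. The maps $U_{pN}\to U_N$ are surjective \cite[14.11]{Bo}. Each $U_N$ is an iterated extension of at most $m$ additive groups, so its exponent divides $p^m$. Therefore $\varprojlim U_N(\overline C)$ is a group of unipotent matrices in $\GL_n(\overline C((s)))$. By Kolchin's theorem it is triangularizable, and so
$$
(u_1-1)\cdots(u_n-1)=0\qquad\text{for all }u_1,\dots,u_n\in U_N(\overline C).
$$
Since $U_N$ is normal, the ideal $I_N$ of $\overline\cA_N$ generated by the elements $u-1$ satisfies $I_N^n=0$.

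The algebra $\overline\cA_N/I_N$ is spanned by the image of the reductive group $H_N/U_N$. A maximal torus of $H_N$ has at most $n$ distinct weights on $V_N$, since $V_N$ is an iterated extension of copies of $V_1$. So its image spans a space of dimension at most $n$, and it has at most $n^2$ weights for its action on $\overline\cA_N$ by conjugation. The image of the root subgroup attached to a root $\alpha$ is parametrized by a polynomial $\sum z^iX_i$, where $X_i$ has weight $i\alpha$. It therefore spans a space of dimension at most $n^2$. The big cell is dense, and it is a product of the torus and at most $m$ root subgroups. Hence $\dim\overline\cA_N/I_N\leq n^{2m+1}$, and $J_N^L=0$ for $L=n^{2m+2}$.

Thus $J=\varprojlim J_N$ is a nilpotent ideal of $\cA=\varprojlim\cA_N\subset\Mat_n(C[[s]])$. The vectors of $C[[s]]^n$ killed by $J$ form a nonzero saturated $C[[s]]$-submodule, stable under $\cA$. Its reduction modulo $s$ is a nonzero subrepresentation of $V_1$, hence equals $V_1$. By Nakayama's lemma, $J=0$. Since $J$ maps onto $J_N$, we get $\cA_N\simeq\cA_1$. This algebra has a faithful simple module, so it is simple, and all its modules are semisimple.
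\end{proof}

\subsection{Removing singularities}\label{sec:sing}

The idea of pushing singularities along the orbits of the operator comes from the study of consistent systems in characteristic zero \cite{SS}. Here the poles of $B$ may depend on $N$, so we work with lattices that do not.

Let $\cX=k^*$ in Cases \bM\ and \bQ, and $\cX=k\setminus\overline{\F}_q$ in Case \bF. Define $\varphi:\cX\to\cX$ by $\varphi(\alpha)=\alpha^b$, $q\alpha$, and $\alpha^q$, respectively. Put $\cO_\alpha=k[[x-\alpha]]$ and $K_\alpha=k((x-\alpha))$. Then $\rho$ induces an isomorphism $K_{\varphi(\alpha)}\to K_\alpha$ that preserves valuations and commutes with $T$. In Case \bM, this uses $p\nmid b$.

A \emph{path} at $\alpha$ is a sequence $(\alpha_i)_{i\geq0}$ in $\cX$ with $\alpha_0=\alpha$, which takes each value finitely often and is of one of two kinds. It is \emph{backward} if $\varphi(\alpha_{i+1})=\alpha_i$ for all $i$, and \emph{forward} if $\varphi(\alpha_i)=\alpha_{i+1}$ for all $i$.

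\begin{lem}\label{lem:paths}
Every $\alpha\in\cX$ has a backward path. Given a finite set $S\subset\cX$, all but finitely many $\alpha$ have a path avoiding $S$.
\end{lem}

\begin{proof}
In Cases \bQ\ and \bF, $\varphi$ is a bijection without periodic points. Both paths at $\alpha$ meet $S$ only if $\alpha$ lies between two points of $S$ on an orbit, which leaves finitely many possibilities.

In Case \bM, every point has $b\geq2$ preimages, at most one of which is periodic. Passing through a nonperiodic one gives a backward path. Let $S^+$ be the union of the forward orbits of the points of $S$. As this is a finite union of orbits, only finitely many points have two preimages in $S^+$. Every other $\alpha\notin S$ has a preimage outside $S^+$, and a backward path through that preimage avoids $S$.
\end{proof}

Let $A\in\GL_n(K_1)$. Given a path at $\alpha$, define $H_i\in\GL_n(K_\alpha)$ by
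\begin{equation}\label{eq:Hi}
H_i=\rho^{-i}(A_{[i]})\quad\text{(backward)},\qquad H_i=A_{[i]}^{-1}\quad\text{(forward)}.
\end{equation}
In the first formula, $\rho^{-i}$ is the isomorphism $K_{\alpha_i}\to K_\alpha$. We have $H_{i+1}=H_i\rho^{-i-1}(A)$ in the first case and $H_{i+1}=H_i\rho^i(A)^{-1}$ in the second. A path eventually avoids the singularities of $A$, so the lattice $H_i\cO_\alpha^n$ is independent of $i$ for large $i$. We call it the \emph{lattice of the path}.

\begin{lem}\label{lem:sing}
Let $A\in\GL_n(K_1)$.
\begin{itemize}
\item[(a)] Assume that, for each $\alpha\in\cX$, all paths at $\alpha$ have the same lattice $\Lambda_\alpha$. Then there is $H\in\GL_n(K_1)$, without singularities in $k\setminus\cX$, such that $H\cO_\alpha^n=\Lambda_\alpha$ for all $\alpha\in\cX$. For any such $H$, the matrix $\rho(H)^{-1}AH$ has no singularity in $\cX$.
\item[(b)] If $A$ is integrable, then the assumption of (a) holds. Moreover, $T(H)^{-1}BH$ has no pole in $\cX$ whenever $B$ satisfies \eqref{eq:int}.
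\end{itemize}
\end{lem}

\begin{proof}
(a) By Lemma \ref{lem:paths}, $\Lambda_\alpha=\cO_\alpha^n$ for almost all $\alpha$. So $H$ exists, because $k[x]$ is a principal ideal domain. A backward path at $\alpha$ extends to a backward path at $\varphi(\alpha)$, and \eqref{eq:Hi} then gives $\rho(\Lambda_{\varphi(\alpha)})=A\Lambda_\alpha$. This means that $\rho(H)^{-1}AH\in\GL_n(\cO_\alpha)$.

(b) Fix a path at $\alpha$ and a matrix $B$ satisfying \eqref{eq:int}. If $j\mid i$, then $T(H_i)^{-1}BH_i$ equals $\rho^{-i}(B)$ in the backward case and $\rho^i(B)$ in the forward case. For large $i$, the matrix $B$ has no pole at $\alpha_i$, so this matrix has entries in $\cO_\alpha[s]/s^N$. The same then holds for $T(H)^{-1}BH$, for any $H\in\GL_n(K_\alpha)$ whose columns generate the lattice of the path.

Consider two paths at $\alpha$ and put $z=x-\alpha$. By the theory of elementary divisors, their lattices are generated by matrices $H$ and $H'=H\operatorname{diag}(z^{e_1},\dots,z^{e_n})$, which do not depend on $N$. The diagonal entries of $T(H)^{-1}BH$ are congruent to $1$ modulo $s$, so they are units. Comparing them with those of $T(H')^{-1}BH'$, we find that
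$$
(z/T(z))^{e_l}=(1+xs/z)^{-e_l}
$$
has coefficients in $\cO_\alpha$ modulo $s^N$, for every $N$. If $e_l=p^\nu w$ with $p\nmid w$, the coefficient of $s^{p^\nu}$ is $-w(x/z)^{p^\nu}$, which has a pole. So all the $e_l$ vanish and the two lattices are equal.
\end{proof}

\subsection{Graded systems}

We say that $A\in\GL_n(K_1)$ is \emph{graded} if, for every $N$, the space $E=K_1^n$ is the direct sum of $k(x^N)$-subspaces $E_{r,N}$, $r\in\Z/N\Z$, such that
$$
xE_{r,N}=E_{r+1,N},\qquad \Sigma_A(E_{r,N})\subset E_{br,N},\qquad E_{r,pN}\subset E_{r,N}.
$$

\begin{propo}\label{prop:graded}
Let $A$ be graded. In Case \bF, assume also that $A$ has no singularity in $\overline{\F}_q$. Then $M_A$ is spanned over $K$ by a finite-dimensional $k$-subspace stable under $\Sigma=\Sigma_A$.
\end{propo}

\begin{proof}
Define $\nabla:E\to E[s]/s^N$ to be multiplication by $(1+s)^r$ on $E_{r,N}$. It is $T$-semilinear, congruent to the identity modulo $s$, and it commutes with $\Sigma$. So $\nabla(Y)=B^{-1}T(Y)$ for a matrix $B$ satisfying \eqref{eq:int} with $j=1$. By Lemma \ref{lem:sing}, we may assume that $A\in\GL_n(k[x,x^{-1}])$ in Cases \bM\ and \bQ, and that $A\in\GL_n(k[x])$ in Case \bF. We may also assume that the matrices $B$, and hence their inverses, have no pole in $\cX$.

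\smallskip
\emph{Case} \bM. For a matrix $X$ of Laurent polynomials in $x$, let $d(X)$ be the largest absolute value of an exponent of $x$ in $X$. From $\rho(B^{-1})=AB^{-1}T(A)^{-1}$ we get
$$
(b-1)\,d(B^{-1})\leq d(A)+d(A^{-1}).
$$
So the homogeneous components of the standard basis vectors lie in a finite-dimensional $k$-space independent of $N$. Their spans increase with $N$, and thus stabilize to a space that is graded for every $N$. It follows that $E$ has a basis $v_1,\dots,v_n$ with $v_i\in E_{w_i,N}$ for all $N$, where $w_i\in\Z_p$.

Write $\Sigma(v_i)=\sum_l h_{il}v_l$. By homogeneity, every exponent occurring in $h_{il}$ is congruent to $bw_i-w_l$ modulo every $N$. So either $h_{il}=0$, or $bw_i-w_l\in\Z$ and $h_{il}\in k^*x^{bw_i-w_l}$. Since $\det(h_{il})\neq0$, multiplication by $b$ permutes the classes of the $w_i$ modulo $\Z$. Hence the $w_i$ are rational. The $k$-span of the vectors $x^{-w_i}v_i\in M_A$ is stable under $\Sigma$.

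\smallskip
\emph{Cases} \bQ\ \emph{and} \bF. Let $|\cdot|$ be the absolute value of $k(x)$ that is trivial on $k$ and satisfies $|x|=2$. The operator $\rho$ is an isometry. Choose $c\geq0$ such that $\Sigma$ has norm at most $2^c$, and take $N>cn$. Let $v\in E_{0,N}$ be nonzero, and let
$$
\Sigma^m(v)+c_{m-1}\Sigma^{m-1}(v)+\cdots+c_0v=0
$$
be its minimal relation. We have $c_i\in k(x^N)$, since $E=E_{0,N}\otimes_{k(x^N)}K_1$. The spectral radius of $\Sigma$ on the submodule generated by $v$ is $\max_i|c_i|^{1/(m-i)}$, as it is read off the Newton polygon of this relation \cite[Section 14.4]{Ke}. So $|c_i|\leq2^{cn}<2^N$, and therefore $|c_i|\leq1$. Thus the module spanned by $v,\dots,\Sigma^{m-1}(v)$ over the local ring at infinity is stable under $\Sigma$. Summing over a basis of $E_{0,N}$ gives a $\Sigma$-stable lattice $L_\infty$ of $E$ at infinity. In Case \bQ, the same argument gives a $\Sigma$-stable lattice $L_0$ at $0$.

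For $D$ large, the required subspace is $k[x]^n\cap x^DL_\infty$ in Case \bF, and $k[x,x^{-1}]^n\cap x^DL_\infty\cap x^{-D}L_0$ in Case \bQ.
\end{proof}

\subsection{Additive relations}

We call $a\in K_1^*$ \emph{elementary} if $a\in k^*$ in Case \bM, if $a=\lambda x^e$ with $\lambda\in k^*$ and $e\in\Z$ in Case \bQ, and if $a=1$ in Case \bF. For $i\in\Z$, a nonzero solution in $F_1$ of
\begin{equation}\label{eq:homog}
\rho(y)=a^iy
\end{equation}
belongs to $C$ in Cases \bM\ and \bF. In Case \bQ, it is a monomial, and it can exist only if $ei=0$. In all cases it belongs to $K_1$ and has no zero or pole in $\cX$.

The next lemma is a variant of the Kolchin--Ostrowski theorem \cite{Ko}. An \emph{additive} polynomial is a linear combination of the monomials $Y_l^{p^\nu}$.

\begin{lem}\label{lem:KO}
Let $a$ be elementary. Let $y=(y_0,\dots,y_m)\in F_1^{m+1}$ satisfy $\rho(y)=ay+g$, with $g\in K_1^{m+1}$, and assume that the $y_l$ are algebraically dependent over $K_1$. Then there are a nonzero additive polynomial $\chi\in K_1[Y]$, an element $h\in K_1$, and $i\in\Z$ such that $P=\chi-h$ satisfies
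$$
P(y)=0\qquad\text{and}\qquad P^\rho(aY+g)=a^iP(Y).
$$
Here $P^\rho$ is obtained by applying $\rho$ to the coefficients. Each coefficient of $\chi$ solves an equation of the form \eqref{eq:homog}. In Case \bQ\ with $e\neq0$, we have $\chi=\sum_l\gamma_lY_l^{p^\nu}$ for a single $\nu$, with $\gamma_l\in k$.
\end{lem}

\begin{proof}
Put $\widetilde\rho(P)=P^\rho(aY+g)$. The ideal of relations of $y$ is stable under $\widetilde\rho$. Let $P_0$ be its monic element with the smallest leading monomial, for a monomial order refining the degree. Then $\widetilde\rho(P_0)=a^{\deg P_0}P_0$. Every divided partial derivative $P_1$ of $P_0$ therefore satisfies $\widetilde\rho(P_1)=a^iP_1$ for some $i$.

Among these derivatives, including $P_0$ itself, choose a nonconstant one $P_1$ of minimal degree. Its divided derivatives of positive order are constant, so $P_1(Y+Z)-P_1(Y)$ does not depend on $Y$. Thus $\chi=P_1-P_1(0)$ is additive. The element $P_1(y)$ solves \eqref{eq:homog}, so it lies in $K_1$, and we take $P=P_1-P_1(y)$. Finally, the coefficient $\gamma$ of $Y_l^{p^\nu}$ satisfies $\rho(\gamma)=a^{i-p^\nu}\gamma$. This gives the last two assertions.
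\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Affine equations of order one}

\begin{propo}\label{prop:order1}
Let $f\in F_1$ be a hyperalgebraic solution of $\rho(f)=af+g$, where $a$ is elementary and $g\in K_1$. Then $f\in K_1$.
\end{propo}

\begin{proof}
Let $m$ be the transcendence degree over $K_1$ of the family of Hasse derivatives of $f$. Write $\rho^i(f)=a_{[i]}f+g_{[i]}$. Given $N$, choose $j$ such that $b^j\equiv1\pmod N$ in Case \bM, $j=N$ in Case \bQ, and $j=1$ in Case \bF. Then $a_{[j]}\in k(x^N)$, and $\rho^j$ commutes with $\delta_n$ for $n<N$. Hence
\begin{equation}\label{eq:deltaf}
\rho^j(\delta_nf)=a_{[j]}\,\delta_nf+\delta_ng_{[j]}\qquad(n<N),
\end{equation}
and the sections of $f$ modulo $N$ satisfy similar equations. So Lemma \ref{lem:KO}, with $\rho^j$ in place of $\rho$, applies to any $m+1$ of these derivatives or sections.

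\smallskip
\emph{Step 1: removing the poles of $g$.} In Case \bF, we first multiply $f$ by a nonzero element of $\F_q[x]$ so that $g$ has no pole in $\overline{\F}_q$. Consider the matrix $A=\left(\begin{smallmatrix}a&g\\0&1\end{smallmatrix}\right)$. The lattice of a path at $\alpha$ is generated by the columns of $\left(\begin{smallmatrix}1&\pi\\0&1\end{smallmatrix}\right)$, where, for large $i$,
$$
\pi=\rho^{-i}(g_{[i]})\quad\text{(backward)},\qquad \pi=-g_{[i]}/a_{[i]}\quad\text{(forward)}.
$$
We claim that the class of $\pi$ modulo $\cO_\alpha$ does not depend on the path.

Suppose that two paths give $\pi$ and $\pi'$, and that $\pi-\pi'$ has a pole of order $v\geq1$. Choose $p^\mu>v$, put $n_l=lp^\mu$ for $0\leq l\leq m$, and take $N>n_m$. Lemma \ref{lem:KO}, applied to $y_l=\delta_{n_l}f$, gives a polynomial $P=\chi-h$. Write $\boldsymbol\delta=(\delta_{n_0},\dots,\delta_{n_m})$. For $i$ a multiple of $j$, the functional equation of $P$ gives
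$$
P^{\rho^i}\bigl(a_{[i]}Y+\boldsymbol\delta g_{[i]}\bigr)=u_i\,P(Y),
$$
where $u_i$ is a power of $a_{[i]}$. Take $i$ so large that $h$ has no pole at $\alpha_i$. For a backward path, set $Y=0$ and apply $\rho^{-i}$. For a forward path, set $Y=\boldsymbol\delta\pi$. In both cases we obtain $P(\boldsymbol\delta\pi)\in\cO_\alpha$. The same holds for $\pi'$, and so
\begin{equation}\label{eq:chi}
\chi\bigl(\boldsymbol\delta(\pi-\pi')\bigr)\in\cO_\alpha .
\end{equation}

All $p$-adic digits of $-v$ of index at least $\mu$ are equal to $p-1$. By Lucas' theorem, $\binom{-v}{n_l}\not\equiv0\pmod p$, so $\delta_{n_l}(\pi-\pi')$ has a pole of order exactly $v+n_l$. The integers $v+n_l$ are distinct and have the same $p$-adic valuation. Hence the integers $p^\nu(v+n_l)$ are pairwise distinct as $(l,\nu)$ varies. The nonzero coefficients of $\chi$ are units at $\alpha$, so this contradicts \eqref{eq:chi}. The claim follows.

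Let $h_0\in K_1$ be the sum of the polar parts of the elements $\pi$ over all $\alpha\in\cX$. This sum is finite by Lemma \ref{lem:paths}. Apply Lemma \ref{lem:sing}(a) with $H=\left(\begin{smallmatrix}1&h_0\\0&1\end{smallmatrix}\right)$. After replacing $f$ by $f-h_0$, we may assume that $g\in k[x,x^{-1}]$ in Cases \bM\ and \bQ, and that $g\in k[x]$ in Case \bF.

\smallskip
\emph{Step 2: conclusion.} In Case \bF, we can solve $\rho(h_1)-h_1=g$ in $k[x]$, one coefficient at a time. Then $f-h_1\in C$, so $f\in K_1$. In the other two cases, write $f=\sum c_nx^n$ and suppose that infinitely many $c_n$ are nonzero.

In Case \bM, for large $n$ we have $ac_n=c_{n/b}$, where $c_{n/b}=0$ if $b\nmid n$. So the support of $f$ is contained in a finite union of geometric progressions of ratio $b$, and it contains one such progression $\{n_0b^i:i\geq0\}$ with $n_0>0$. Choose $N$ such that the integers $r_l=n_0b^l$, $0\leq l\leq m$, are nonzero and distinct modulo $N$. The sections $f_{r_l}$ have infinite disjoint supports, and all their exponents have the $p$-adic valuation of $n_0$. Hence the series $f_{r_l}^{p^\nu}$ have pairwise disjoint supports. By Lemma \ref{lem:KO}, a nontrivial $k$-linear combination of them is rational. Its support is infinite and has unbounded gaps, which is impossible for a rational function.

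In Case \bQ, for large $n$ we have $q^nc_n=\lambda c_{n-e}$. This forces $e\neq0$, since $q$ is not a root of unity. So there is $n_0$ such that $c_n\neq0$ for all $n=n_0+i|e|$, $i\geq0$. Choose $N$ such that the integers $r_l=n_0+l|e|$, $0\leq l\leq m$, are distinct modulo $N$. By Lemma \ref{lem:KO}, a nontrivial combination $\sum\gamma_lf_{r_l}^{p^\nu}$ is rational. Its terms have disjoint supports. So, for some $l$, the sequence $u_i=c_{r_l+iN|e|}^{p^\nu}$ eventually satisfies a linear recurrence with constant coefficients. On the other hand, for large $i$ we have $u_{i+t}/u_i=\lambda_tq^{\kappa it}$, where $\kappa$ is a nonzero integer and $\lambda_t\in k^*$ does not depend on $i$. Dividing the recurrence by $u_i$, we obtain a nonzero polynomial vanishing at $q^{\kappa i}$ for all large $i$. This is a contradiction.

Thus $f$ is a Laurent polynomial in both cases.
\end{proof}

\subsection{Irreducible Galois groups}

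\begin{propo}\label{prop:irred}
Let $A\in\GL_d(K_1)$. Assume that $G_1^0$ acts irreducibly on $V_1$ and that $\dim G_N$ is bounded. Then $d=1$, and $A$ is equivalent over $K$ to an elementary element.
\end{propo}

\begin{proof}
By Proposition \ref{prop:rigid}, the projection $V_N\to V_1$ has a $G_N^0$-equivariant section. By Theorem \ref{thm:PV} and Lemma \ref{lem:iterate}, the projection $P_N\to M_A$ then has a $K$-linear section commuting with the $j$-th powers of the operators, for $j$ sufficiently divisible. Its matrix $B\in\GL_d(K[s]/s^N)$ satisfies \eqref{eq:int}.

We may take $B$ over $K_1$. Indeed, in Cases \bM\ and \bQ, we project its entries onto the summand $K_1$ of $K=\bigoplus_{w\in\Q\cap[0,1)}x^wK_1$. In Case \bQ, this projection commutes with $\rho$. In Case \bM, it does so on $k(x^{1/e})$ when $e$ is prime to $b$. The entries of $B$ lie in such a field, because $B=T(A_{[i]})^{-1}\rho^i(B)A_{[i]}$ for all multiples $i$ of $j$. Thus $A$ is integrable.

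\smallskip
\emph{Case} \bF. Here $j=1$. Let $U\in\GL_d(F_0)$ be a fundamental matrix, and let $E\subset F_0$ be the $K$-span of its entries. Both $T(U)$ and $BU$ are invertible solutions of $\rho(Y)=T(A)Y$ modulo $s^N$. So $T(U)\equiv BU\Gamma$ for some $\Gamma\in\GL_d(C[s]/s^N)$. Hence $E$ is stable under all the $\delta_n$, and taking sections makes $(E,\rho)$ graded. By Lemma \ref{lem:Fq} and Proposition \ref{prop:graded}, $E$ is spanned by a finite-dimensional $\rho$-stable $k$-space. By Lang's theorem, that space is spanned by $\rho$-fixed elements, which lie in $C$. Thus $U\in\GL_d(K)$ and $A$ is equivalent to the identity matrix. Irreducibility gives $d=1$.

\smallskip
\emph{Cases} \bM\ \emph{and} \bQ. Take $j$ sufficiently divisible, so that in particular $\rho^j$ fixes $s$ modulo $s^N$. By Schur's lemma, the endomorphisms of the $j$-th iterate of $M_A$ are the scalars in $k$. So a solution $B$ of \eqref{eq:int} is unique up to a unit of $k[s]/s^N$. Therefore the map
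$$
\nabla(X)=B^{-1}T(X)B,\qquad X\in E=\Mat_d(K_1),
$$
does not depend on the choice of $B$, and these maps are compatible as $N$ varies. The matrix $T(A)^{-1}\rho(B)A$ also satisfies \eqref{eq:int}, so it is a scalar multiple of $B$. It follows that $\nabla$ commutes with the operator $\Sigma(X)=A^{-1}\rho(X)A$ of $E$.

Write $B=B(c,x)$, where $c=1+s$ is the coordinate of the group scheme $\mu_N$, and let $c'$ be a second such coordinate. Both $B(cc',x)$ and $B(c,c'x)B(c',x)$ are invertible solutions of
$$
\rho^j(X)A_{[j]}(x)=A_{[j]}(cc'x)X .
$$
By Schur's lemma again, they differ by a scalar. This says that $\nabla$ is an action of $\mu_N$ on $E$, that is, a grading by $\Z/N\Z$, with $E_{r,N}=\{X:\nabla(X)=c^rX\}$. Since $\nabla$ is $T$-semilinear and commutes with $\Sigma$, the system defined by $(E,\Sigma)$ is graded.

By Proposition \ref{prop:graded}, $E\otimes_{K_1} K$ is spanned by a finite-dimensional $\Sigma$-stable $k$-space. Triangularizing $\Sigma$ on that space gives a complete flag of submodules of $E\otimes_{K_1} K$. So $G_1$ acts on $\operatorname{End}(V_1)$ through a solvable group. The kernel of this action consists of scalars, and hence $G_1^0$ is solvable. By the Lie--Kolchin theorem, $d=1$.

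Finally, Lemma \ref{lem:sing} shows that $A$ is equivalent to a monomial $\lambda x^e$. In Case \bM, this is equivalent to $\lambda$, since $x^e=\rho(u)/u$ for $u=x^{e/(b-1)}$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that some $f\in F_0\setminus K$ is hyperalgebraic. Then $1$ and the $\rho^i(f)$ span a finite-dimensional $\rho$-stable $K$-space of hyperalgebraic elements of $F_0$, which strictly contains $K$. Among all spaces with these properties, choose one, say $W$, of minimal dimension. In Cases \bM\ and \bQ, we take the minimum over all positive powers of $\rho$ as well, and we replace $\rho$ by the corresponding power.

Let $f_1,\dots,f_d,1$ be a basis of $W$. It solves a system with matrix
$$
A'=\begin{pmatrix}A&g\\0&1\end{pmatrix},\qquad A\in\GL_d(K),\quad g\in K^d .
$$
We may assume that all these data lie in $K_1$ and $F_1$. By Proposition \ref{prop:bounded}, the Galois groups of the prolongations of $A'$ have bounded dimension. The prolongations of $A$ are submodules of those of $A'$, so their Galois groups $G_N$ have bounded dimension too.

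The module $M_A$ is dual to $W/K$. By the minimality of $W$ and Lemma \ref{lem:iterate}, $G_1^0$ acts irreducibly on $V_1$. Proposition \ref{prop:irred} shows that $d=1$ and that, after multiplying $f_1$ by an element of $K^*$, we may assume that $A$ is elementary. Changing the variable once more if needed, we can apply Proposition \ref{prop:order1}. It gives $f_1\in K$, a contradiction.
\end{proof}

\section{Proofs of the applications}\label{sec:conseq}

\subsection{Congruences}

\begin{proof}[Proof of Theorem \ref{thm:cong}]
Suppose that $f$ is differentially algebraic. Its Hasse derivatives lie in $R[[x]]$ and generate a field of finite transcendence degree $m$ over $\C$. By linear algebra, any $m+1$ of them satisfy a nonzero polynomial relation over $\mathrm{Frac}(R)$. Choose a valuation ring of $\mathrm{Frac}(R)$ dominating $R_{\mathfrak p}$. Divide the relation by a coefficient of minimal valuation and reduce it. We obtain a nonzero relation between the corresponding Hasse derivatives of the reduction $\overline f$.

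Thus $\overline f$ is hyperalgebraic over an algebraic closure $k$ of the residue field. By Theorem \ref{thm:main}, $\overline f\in K\cap k((x))=k(x)$, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:auto}]
There is a prime power $p^i$ dividing $m$ such that $(a_n)$ is eventually periodic modulo $p^{i-1}$ but not modulo $p^i$. Let $u_n$ be the least nonnegative residue of $a_n$ modulo $p^{i-1}$, and put $a_n'=(a_n-u_n)/p^{i-1}$. The sequence $(a'_n\bmod p)$ is $b$-automatic and not eventually periodic. Its generating series over $\F_p$ is therefore $b$-Mahler and irrational. By Theorem \ref{thm:cong}, $\sum a'_nx^n$ is hypertranscendental. Since $\sum u_nx^n$ is rational, the result follows.
\end{proof}

\begin{rem}\label{rem:ADH}
Let $f\in\C[[x]]$ be an irrational solution of $\sum_{i=0}^n a_i(x)f(x^{b^i})=0$, with $a_0a_n\neq0$ and $\deg a_i\leq D$. The recurrence given by this equation shows that the coefficients of $f$ and of the $a_i$ lie in a finitely generated ring $R$. Let $P/Q$ be a rational solution in lowest terms, over any residue field where $a_n\neq0$. Then $Q(x^{b^n})$ divides $a_n\prod_{i<n}Q(x^{b^i})$, so $\deg Q\leq D$. Comparing degrees in the equation gives $\deg P\leq2D$. The fact that $f$ is not such a fraction is expressed by the nonvanishing of a determinant in its coefficients. Invert in $R$ this determinant, the integer $b$, and a nonzero coefficient of $a_n$. Then Theorem \ref{thm:cong} applies to any maximal ideal, and we recover the Mahler case of \cite{ADH}.
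\end{rem}

\subsection{Periods}

We are now in Case \bF. Theorem \ref{thm:main} concerns derivatives with respect to $x$, whereas a period is differentiated with respect to $\theta$. We pass from one to the other through the coordinate ring of the Galois group, using the following lemma twice.

\begin{lem}\label{lem:tensor}
Let $\cA$ and $\mathcal B$ be countably generated, geometrically integral algebras over a field $L$. Let $a_1,\dots,a_n\in\cA[[s]]$ have linearly independent constant terms, and let $b_1,\dots,b_n\in\mathcal B[[s]]$. If $\sum a_i\otimes b_i\in(\cA\otimes_L\mathcal B)[[s]]$ is small, then every $b_i$ is small.
\end{lem}

\begin{proof}
Let $\Omega$ be an uncountable algebraically closed extension of $L$. By the Nullstellensatz, no nonzero element of $\cA\otimes_L\Omega$ vanishes at all $\Omega$-points. So there are $L$-homomorphisms $y_1,\dots,y_n:\cA\to\Omega$ such that the matrix $(y_l(a_i))$ is invertible modulo $s$, and hence over $\Omega[[s]]$. The series $\sum_iy_l(a_i)b_i$ are small over $\Omega$. Inverting the matrix, we see that the $b_i$ are small over $\Omega$, and therefore over $L$.
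\end{proof}

We also need the following theorem of Papanikolas \cite[Theorem 5.2.2]{Pa}, in the form given by Chang \cite[Theorem 1.2]{Ch}. It rests on the criterion of \cite{ABP}.

\begin{theo}\label{thm:ABP}
If $\Psi$ satisfies \eqref{eq:motive}, then $\operatorname{trdeg}_kk(\Psi(\theta))=\operatorname{trdeg}_KK(\Psi)$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{thm:periods}]
Suppose that $\alpha\in\cP\setminus k$ is hyperalgebraic. Using block diagonal matrices, write $\alpha=P(\Psi(\theta))$, where $\Psi$ satisfies \eqref{eq:motive} and $P$ is a regular function on $\GL_n$ over $k$. Let $R_N\subset F_0$ and $G_N$ be the Picard--Vessiot rings and Galois groups of the prolongations of $\Phi$. Put
$$
R_\infty=\bigcup_NR_N,\qquad \cO_\infty=\bigcup_N\cO(G_N)=(R_\infty\otimes_KR_\infty)^\rho .
$$
The map $T$ acts diagonally on $R_\infty\otimes_KR_\infty$ and commutes with $\rho$, so it maps $\cO_\infty$ to $\cO_\infty[[s]]$. Let $\gamma=(\Psi^{-1}\otimes1)(1\otimes\Psi)$ be the universal element of $G_1$. The coaction $R_\infty\to R_\infty\otimes_C\cO_\infty$ sends $T(\Psi)$ to $T(\Psi)T(\gamma)$. We view $k$ as an algebraic closure of $C$, by means of $x\mapsto\theta$.

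\smallskip
\emph{Step 1: the periods form a torsor.} Let $\cP_N$ be the $k$-algebra generated by $\det\Psi(\theta)^{-1}$ and the coefficients of $\Psi(\theta(1+s))$ modulo $s^N$. Let $O$ be the local ring of $k[x]$ at $\theta$, which contains $C$. Let $R_N'\subset R_N$ be the $O$-algebra generated by $\det\Psi^{-1}$ and the coefficients of $T(\Psi)$ modulo $s^N$. The coaction defines a surjection
$$
R_N'\otimes_OR_N'\to R_N'\otimes_C\cO(G_N).
$$
It is an isomorphism, since it becomes one over $K$ and its source is flat over $O$.

Evaluation at $\theta$ maps $R_N'/(x-\theta)$ onto $\cP_N$. So $R_N'/(x-\theta)$ is the ring of a nonempty $G_N$-torsor over $k$. It is thus a domain of dimension $\dim G_N$. The prolongations satisfy \eqref{eq:motive}, so by Theorem \ref{thm:ABP} the domain $\cP_N$ has the same dimension. Hence $\cP_N=R'_N/(x-\theta)$. Setting $\cP_\infty=\bigcup\cP_N$, we obtain a coaction
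$$
\Delta:\cP_\infty\to\cP_\infty\otimes_C\cO_\infty,\qquad \Delta\bigl(\Psi(\theta(1+s))\bigr)=\Psi(\theta(1+s))\,T(\gamma).
$$
Write
\begin{equation}\label{eq:coaction}
\Delta(\alpha)=P(\Psi(\theta)\gamma)=\sum_l\alpha_l\,w_l(\gamma),
\end{equation}
where the $\alpha_l\in\cP_1$ are linearly independent over $k$ and the $w_l$ are regular functions on $\GL_n$ over $k$. Since $\alpha\notin k$ and $\cP_1$ is the ring of a torsor, some $w_l$ is not constant on $G_1$.

\smallskip
\emph{Step 2: comparing the two derivatives.} A comparison of this kind appears in the work of Namoijam and Papanikolas \cite{NP}. Choose a finite extension $L=\F((u))$ of $\F_q((1/\theta))$, with $\F$ a finite field and $u\in k$. We take $L$ large enough to contain the coefficients of $\Psi$, $\Phi$, $P$, the $w_l$, and of polynomials expressing the $\alpha_l$ in terms of $\Psi(\theta)^{\pm1}$. Let $D:L\to L[[v]]$ be the Taylor homomorphism $u\mapsto u+v$. It maps $k\cap L$ into $k[[v]]$, and by assumption $D(\alpha)$ is small over $k$. Write $D(\theta)=\theta(1+\eps)$, where $\eps\in vk[[v]]$ is nonzero.

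For $i\geq1$ we have $\Psi=\Pi_i\Psi_i$, where $\Psi_i=\rho^{-i}(\Psi)$ and $\Pi_i=\rho^{-1}(\Phi)\cdots\rho^{-i}(\Phi)$. The matrix $\Pi_i(\theta)$ is invertible by \eqref{eq:motive}. The coefficients of the entire matrix $\Psi_i$ are $q^i$-th powers in $L$, so $D$ fixes them modulo $v^{q^i}$. Hence, modulo $v^{q^i}$,
\begin{align*}
D(\Psi(\theta))&\equiv D(\Pi_i(\theta))\,\Psi_i(\theta(1+\eps))\\
&= D(\Pi_i(\theta))\,\Pi_i(\theta(1+\eps))^{-1}\,\Psi(\theta(1+\eps)).
\end{align*}
As $i$ is arbitrary, $D(\Psi(\theta))=\Xi\,\Psi(\theta(1+\eps))$ for some $\Xi\in\GL_n(k[[v]])$. Thus $D(\Psi(\theta))$ has its coefficients in $\cP_\infty$, and
\begin{equation}\label{eq:DeltaD}
\Delta\bigl(D(\Psi(\theta))\bigr)=D(\Psi(\theta))\,T_\eps(\gamma),
\end{equation}
where $T_\eps$ denotes $T$ followed by the substitution $s=\eps$.

\smallskip
\emph{Step 3: a hyperalgebraic function on the group.} The homomorphisms $D$ and $T_\eps$ agree on $C$, so we can apply $D\otimes T_\eps$ to the identity \eqref{eq:coaction} in $L\otimes_C\cO(G_1)$. By \eqref{eq:DeltaD}, the result reads
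$$
\Delta(D(\alpha))=\sum_lD(\alpha_l)\,w_l^D(T_\eps(\gamma)),
$$
where $w_l^D$ is obtained by applying $D$ to the coefficients of $w_l$. The left side is small. By Lemma \ref{lem:tensor}, applied to the $k$-algebras $\cP_\infty$ and $k\otimes_C\cO_\infty$, each $w_l^D(T_\eps(\gamma))$ is small.

Choose $l$ with $w_l$ nonconstant on $G_1$, and choose $\nu$ such that $w=w_l(\gamma)^{p^\nu}$ lies in $C^{\mathrm{sep}}\otimes_C\cO(G_1)$. By Hensel's lemma, $T$ extends uniquely to $C^{\mathrm{sep}}$, the extension commutes with $\mathrm{Gal}(C^{\mathrm{sep}}/C)$, and $D=T_\eps$ on $C^{\mathrm{sep}}\cap L$. So $T_\eps(w)$ is small, and by Lemma \ref{lem:small} so is $T(w)$. The same holds for the conjugates of $w$, and hence for their elementary symmetric functions. These lie in $\cO(G_1)$. They are not all in $C$, since $w$ is transcendental over $C$. We have thus found $w'\in\cO(G_1)\setminus C$ such that $T(w')$ is small.

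\smallskip
\emph{Step 4: conclusion.} Write $w'=\sum f_i'\otimes f_i$ in $R_1\otimes_KR_1$, with the $f'_i$ linearly independent over $K$. Then $T(w')=\sum T(f_i')\otimes T(f_i)$. By Lemma \ref{lem:tensor}, applied over $K$ with both algebras equal to $R_\infty$, every $f_i$ is hyperalgebraic. Theorem \ref{thm:main} gives $f_i\in K$ for all $i$. So $w'\in(R_1\otimes1)^\rho=C$, a contradiction.
\end{proof}

\end{document}
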